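\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{remark}{Remark}
\newtheorem*{notes}{Notes}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\d{{\rm d}}
\def\w{\wedge}
\def\eps{\varepsilon}
\def\Nhat{\hat{N}}
\def\bfd{{\bf d}}
\DeclareMathOperator\GG{G}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\Exp{Exp}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\diag{diag}

\begin{document}

\title{Lawson--Osserman Singularities in Compact Manifolds with $\GG_2$ Holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct compact embedded coassociative 4-folds, in a compact manifold with $\GG_2$ holonomy, whose singularities are modelled on the Lawson--Osserman cone. This is the only non-planar coassociative cone known to be stable. Our examples can have any number of singular points, they survive every small deformation of the $\GG_2$ structure, and they are limits of smooth compact coassociative 4-folds. We obtain them as two-valued graphs over a collapsing $K3$ surface, with the singularities at the centres of its Taub--NUT regions.
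\end{abstract}

\section{Introduction}

Coassociative 4-folds, introduced by Harvey and Lawson \cite{HarLaw}, are volume-minimizing submanifolds of manifolds with $\GG_2$ holonomy. Their simplest singularities are isolated points modelled on cones. Lotay \cite{Lotaycs,Lotaydesing,Lotayobs} developed deformation and gluing theories for these, in parallel with Joyce's theory for special Lagrangians \cite{JoyceSL}. In \cite{Lotaystab} he defined the \emph{stable} coassociative cones and showed that there is just one homogeneous example other than the plane. It is the \emph{Lawson--Osserman cone}, which was discovered in \cite{LO} as a Lipschitz solution of the minimal surface system that is not $C^1$.

We prove that this singularity occurs in compact manifolds with $\GG_2$ holonomy, for an open set of $\GG_2$ structures, and that smooth compact coassociative 4-folds degenerate to it.

\subsection{Motivation}

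To count coassociative 4-folds, or to build fibrations from them, one has to know which singularities they develop. Stable cones are the natural first candidates. However, the examples in compact $\GG_2$ holonomy manifolds studied in \cite{Lotaystab,Lotayobs}, and the singular fibres of Englebert's fibrations \cite{Englebert}, are perturbations of nodal complex surfaces. Their tangent cones are complex, and a singular complex cone with smooth link is never stable \cite[$\S$6]{Lotaystab}.

The Lawson--Osserman cone has no counterpart in complex geometry, so there is no algebraic variety from which to start. It is well understood locally \cite{HarLaw,Lotaystab,DingZhang}, and symmetry reduction produces singular coassociative 4-folds in the non-compact Bryant--Salamon manifolds \cite{Kawai,KarLot}. We know of no earlier example in a compact manifold with $\GG_2$ holonomy. The coassociative 4-folds that Gutwein \cite{Gutwein} found in generalized Kummer constructions are smooth. Imagi \cite{Imagi} realized the stable special Lagrangian $T^2$-cone in a compact manifold, but in the almost Calabi--Yau setting, where the metric need not be Ricci-flat.

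\subsection{Summary}

Our main result is the following.

\begin{thm}\label{mainthm}
There is a compact simply connected 7-manifold $M$, with $b^2(M)=12$ and $b^3(M)=43$, which has the following property. For each $k\geq1$ there is a torsion-free $\GG_2$ structure $\varphi$ on $M$, with holonomy $\GG_2$, such that every closed $\GG_2$ structure $\varphi'$ sufficiently $C^\infty$-close to $\varphi$ admits a compact, connected, embedded coassociative 4-fold $N$ with exactly $k$ singular points, all modelled on the Lawson--Osserman cone.
\end{thm}

No cohomological condition is imposed on $\varphi'$, so these singularities occur over an open subset of the 43-dimensional moduli space of $\GG_2$ holonomy metrics. They also lie on the boundary of the moduli space of smooth coassociative 4-folds.

\begin{thm}\label{smooththm}
Each $N$ given by Theorem \ref{mainthm} is the limit as $\tau\to0$ of smooth compact coassociative 4-folds $N_\tau$ in the same $(M,\varphi')$. After rescaling by $\tau^{-1}$ at any singular point of $N$, the $N_\tau$ converge to the Harvey--Lawson smoothing of the cone.
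\end{thm}

Near a singular point $N$ is a Lipschitz graph. Taking $\varphi'$ torsion-free, we therefore get a closed version of the phenomenon found by Lawson and Osserman.

\begin{cor}
There is a compact simply connected Ricci-flat manifold containing a closed Lipschitz submanifold which minimizes volume in its homology class and is not $C^1$.
\end{cor}

In $\S$\ref{coasssec} we recall the cone and reduce the circle-invariant coassociative equation over a Gibbons--Hawking space to
$$\det\nabla^2u=V\Delta u.$$
This is analogous to the reduction for associatives in \cite{DonSca,EsfLi}. In $\S$\ref{modelsec} we find four radial models, including one over the Atiyah--Hitchin manifold, which are all asymptotic to $u=\frac{\sqrt3}{2}|y|^2$. One of them has a Lawson--Osserman singularity at a pole of $V$.

In $\S$\ref{pertsec} we prove a perturbation theorem whose constants do not depend on the volume or diameter. In $\S$\ref{G2sec} we build the ambient manifold from a symmetric case of Foscolo's collapsing $K3$ surfaces \cite{Foscolo} and the resolution theorem of Joyce and Karigiannis \cite{JoyKar}. Calibrated surfaces in these $K3$ surfaces were studied in \cite{Foscolo,PicTri}. In $\S$\ref{exsec} we glue the models to a flat 4-torus and prove Theorem \ref{mainthm}, and in $\S$\ref{desingsec} we prove Theorem \ref{smooththm}.

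\begin{remark}
Persistence of the singularities does not follow from stability alone. The cone has a square-integrable Jacobi field of order $-\frac32$, which the stability index does not count and which we must remove by a global argument. We do not address the question, raised in \cite{Lotaystab}, of whether other stable cones exist.
\end{remark}

\begin{notes}
\begin{itemize}\item[]
\item[(a)] Homology and cohomology have real coefficients, and $\Delta=\sum\partial_i^2$ on $\R^3$.
\item[(b)] Asymptotic estimates are understood to hold together with the corresponding estimates for derivatives.
\end{itemize}
\end{notes}

\section{Coassociative 4-folds}\label{coasssec}

In this section we fix notation and collect the facts we need about the cone.

\subsection{Circle symmetry}

If $(\omega_1,\omega_2,\omega_3)$ is a hyperk\"ahler triple on a 4-manifold $X$, then
\begin{equation}\label{phieq}
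\varphi=\d x_{123}-\sum_{i=1}^3\d x_i\w\omega_i
\end{equation}
is a torsion-free $\GG_2$ structure on $\R^3\times X$. For flat $X=\R^4$ we write $\varphi_0$, and we use coordinates $z=(x,q)$.

\begin{dfn}
A 4-dimensional submanifold $N$ of a 7-manifold with a closed $\GG_2$ structure $\varphi$ is \emph{coassociative} if $\varphi|_N=0$. We orient it by $*\varphi$. Then $v\mapsto(v\lrcorner\varphi)|_N$ identifies the normal bundle with the bundle $\Lambda^+$ of self-dual 2-forms \cite{McLean}.
\end{dfn}

\begin{dfn}
Let $V$ be a harmonic function of $y\in\R^3$, and let $\theta$ be a connection on a circle bundle, with period $2\pi$, such that $\d\theta=*\d V$. The \emph{Gibbons--Hawking triple} is
$$\omega_1=\d y_1\w\theta+V\d y_2\w\d y_3$$
and its cyclic permutations. It is hyperk\"ahler where $V>0$. At a pole of the form $1/(2s)$, where $s$ is the distance to the pole, it extends smoothly over one added point, called a \emph{nut}.
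\end{dfn}

\begin{lem}\label{graphlem}
Let $u$ be a function of $y$ and let $N_u$ be the circle-invariant 4-fold $\{x=\nabla u(y)\}$. Then
$$\varphi|_{N_u}=(\det\nabla^2u-V\Delta u)\,\d y_{123}.$$
\end{lem}

\begin{proof}
The coefficient of $\theta$ in \eqref{phieq} is $-\sum\d x_i\w\d y_i$, which vanishes on a gradient graph. The remaining terms give the formula.
\end{proof}

\subsection{The Lawson--Osserman cone}

Flat $\R^4$ is the case $V=1/(2s)$, where $s=|y|=\frac12|q|^2$ and $q\mapsto y$ is the Hopf map.

\begin{ex}\label{LOex}
The \emph{Lawson--Osserman cone} $C$ and its \emph{Harvey--Lawson smoothing} $A$ \cite[$\S$IV.3]{HarLaw} are the coassociative 4-folds
\begin{align*}
C&=\{x=\tfrac{\sqrt5}{2}|q|\,y/s\},\\
A&=\{x=f{\bf n},\ y=s{\bf n}\,:\,{\bf n}\in\mathcal{S}^2,\ f\geq1,\ s=\tfrac25(f^2-f^{-1/2})\}.
\end{align*}
The link $L$ of $C$ is a 3-sphere. The smooth manifold $A$ is a 2-plane bundle over $\mathcal{S}^2$, and for large $|q|$ it is the graph
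\begin{equation}\label{Aeq}
x=\big(\tfrac{\sqrt5}{2}|q|+c_A|q|^{-3/2}+O(|q|^{-4})\big)\,y/s,\qquad c_A>0.
\end{equation}
\end{ex}

\begin{dfn}
A point of $N$ is a singularity \emph{modelled on the Lawson--Osserman cone} if there are coordinates $z=(x,q)$ centred there, with $\varphi=\varphi_0$ at the origin, in which $N$ is a graph
$$x=\tfrac{\sqrt5}{2}|q|\,y/s+O(|q|^{1+\kappa})$$
for some $\kappa>0$. This is a conical singularity in the sense of \cite[Definition 3.2]{Lotaystab}. We shall obtain $\kappa=\frac15$.
\end{dfn}

Put $t=\log|z|$, so that $C$ is conformal to the cylinder $\R\times L$. Self-dual forms on $C$ can be written as $*\gamma+\gamma\w\d t$, where $\gamma$ is a $t$-dependent 1-form on $L$. If $c_L=-*\d$ is the curl operator of $L$, then
\begin{equation}\label{cyleq}
\d(*\gamma+\gamma\w\d t)=\d t\w*(\partial_t\gamma-c_L\gamma)+\d_L\!*\!\gamma.
\end{equation}
An eigenform $\gamma$ of $c_L$ with eigenvalue $\nu\neq0$ thus gives a closed self-dual form $e^{\nu t}(*\gamma+\gamma\w\d t)$. We call this a \emph{mode of order $\nu$}. We use the following result, which expresses the stability of $C$.

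\begin{prop}[{\cite[Corollary 5.8]{Lotaystab}}]\label{specprop}
The eigenvalues of $c_L$ in $(0,\frac{16}{5}]$ are $\frac12$, $2$ and $3$, with multiplicities $1$, $7$ and $10$. The modes of order $2$ and $3$ are exactly the forms $(v\lrcorner\varphi_0)|_C$, where $v$ is a constant vector field or an element of $\mathfrak{g}_2$ respectively.
\end{prop}

By \eqref{Aeq}, the modes of order $\frac12$ are spanned by $\zeta_0=(v_0\lrcorner\varphi_0)|_C$, where $v_0=|q|^{-3/2}y/s$ points in the $x$ directions.

\section{Local models}\label{modelsec}

We now construct the complete coassociative 4-folds that we shall glue together.

Let $e_1,e_2,e_3$ be the columns of a matrix in $\SO(3)$. Define left-invariant forms $\sigma_j$ by $\d e_1=\sigma_3e_2-\sigma_2e_3$ and its cyclic permutations. Given functions $a,b,c$ of a variable $p$, consider the $\R^3$-valued form $\omega=\sum e_j\Omega_j$, where
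$$\Omega_1=a\,\d p\w\sigma_1+bc\,\sigma_2\w\sigma_3$$
and $\Omega_2,\Omega_3$ are obtained cyclically. It is closed, and hence hyperk\"ahler, exactly when $(ab)'=a+b-c$ and the cyclic equations hold.

We need three spaces. Each is given, at least asymptotically, by the Gibbons--Hawking triple $\omega^0$ with potential $V_0=1+m/s$ and connection $\theta_0$. For $m\neq0$ this triple has the form above, with
$$y=se_3,\quad\theta_0=m\sigma_3,\quad a=b=s\sqrt{V_0},\quad c=m/\sqrt{V_0},\quad\d p=\sqrt{V_0}\,\d s.$$
\begin{itemize}
\item For $m=0$ we have flat $\R^3\times\mathcal{S}^1$.
\item For $m=\frac12$ we have \emph{Taub--NUT space}, with orbits $\SU(2)$. Its triple is the flat one on $\R^4$ plus $(\d y_2\w\d y_3,\d y_3\w\d y_1,\d y_1\w\d y_2)$. Hence $\varphi=\varphi_0+O(|z|^2)$.
\item For $m=-2$ we have the \emph{Atiyah--Hitchin manifold} \cite{AtiHit,GibMan}; see also \cite[$\S$3]{Foscolo}. Here $a,b,c$ are analytic on $[0,\infty)$, with $a(0)=0$, $a'(0)=2$, $b(0)=-c(0)>0$, and $a,b>0$ for $p>0$. The orbits are $\SO(3)/\Z_2^2$ for $p>0$ and $\R{\mathbb P}^2$ for $p=0$. The double cover of the end is the circle bundle of $\omega^0$, and the deck transformation acts by $(y,\theta_0)\mapsto(-y,-\theta_0)$. There the triple differs from $\omega^0$ by exponentially decaying terms.
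\end{itemize}

On the 4-fold $\{x=f(p)e_3\}$, the components of $\d x$ in the frame $e_j$ are $(f\sigma_2,-f\sigma_1,f'\d p)$. Substituting in \eqref{phieq}, we find that it is coassociative if and only if
\begin{equation}\label{ODE}
f'(f^2-ab)=f(a+b).
\end{equation}
For the triple $\omega^0$ this becomes
\begin{equation}\label{GHODE}
D\,\frac{\d f}{\d s}=2V_0sf,\qquad\text{where }D=f^2-V_0s^2.
\end{equation}
This is also the equation of Lemma \ref{graphlem} for radial $u$ with $\d u/\d s=f$, so it is valid for $m=0$ as well.

\begin{prop}\label{modelprop}
There are the following properly embedded connected coassociative 4-folds.
\begin{itemize}
\item[\emph{(LO)}] A graph over Taub--NUT space which is smooth except at the nut, where $x=\frac{\sqrt5}{2}|q|(1+O(|q|^2))\,y/s$.
\item[\emph{(S)}] A smooth 2-plane bundle over $\mathcal{S}^2$ in $\R^3\times(\text{Taub--NUT})$.
\item[\emph{(AH)}] A smooth 2-plane bundle over $\R{\mathbb P}^2$ in $\R^3\times(\text{Atiyah--Hitchin})$.
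\item[\emph{(L)}] A smooth $\R\times\mathcal{S}^2\times\mathcal{S}^1$ in $\R^3\times\R^3\times\mathcal{S}^1$.
\end{itemize}
The first three have one end, of the form $x=f(s)y/s$. The last has two, of the form $x=\pm f(s)y/s$. In every case
\begin{equation}\label{asymeq}
f=\sqrt3\,s+k_1+k_2s^{-1}+O(s^{-2}\log s),
\end{equation}
where $k_1=\frac{3\sqrt3}{4}m$ and $k_2=mk_1-\frac{\sqrt3}{2}k_1^2$.
\end{prop}

\begin{proof}
We first start each solution. We use the Briot--Bouquet theorem: if $G$ is analytic, $G(0,w_0)=0$ and $\partial_wG(0,w_0)<0$, then $\varsigma\,\d w/\d\varsigma=G(\varsigma,w)$ has an analytic solution with $w(0)=w_0$.

For (LO) put $f=\sqrt s\,w(s)$. Then \eqref{GHODE} reads
$$s\frac{\d w}{\d s}=\frac{w(\frac52+5s-w^2)}{2(w^2-s-\frac12)}.$$
The theorem applies with $w_0^2=\frac52$, and $D=2s+O(s^2)$.

For (S) take $f(0)=1$, where \eqref{GHODE} is regular. The set $\{x=f(s){\bf n},\ y=s{\bf n}\}$ is then the tautological bundle over the sphere of directions ${\bf n}$. It is smooth because $s=\frac12|q|^2$ is smooth.

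For (L) take the positive solution of $f^3-3fs^2=1$, and let $s$ range over $\R$ in $\{x=f{\bf n},\ y=s{\bf n}\}$. This is the product of a Lawlor neck with a circle.

For (AH) put $\varsigma=f^2$ and $p=\varsigma w(\varsigma)$. Then \eqref{ODE} reads
$$\varsigma\frac{\d w}{\d\varsigma}=\frac{1-w\,ab/p}{2(a+b)}-w.$$
At $\varsigma=0$ the right side is $1/(2b(0))-2w$. So there is an analytic solution with $w(0)=1/(4b(0))$, and $f^2-ab\sim\frac12f^2$. Rotation about $e_1$ through an angle $\vartheta$ turns $x=fe_3$ through $\vartheta$ and the normal plane of $\R{\mathbb P}^2$ through $2\vartheta$. In complex coordinates on these planes, the 4-fold is therefore the graph of $x\mapsto w(|x|^2)x^2$ over the bundle $\{x\perp e_1\}\to\R{\mathbb P}^2$. Hence it is smooth. Its end is the double cover of the end of the Atiyah--Hitchin manifold.

In all cases $W=f^2/(ab)>1$ initially, where we take $a=b=p=s$ and $c=0$ for (L). By \eqref{ODE},
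$$(\log W)'=\frac{2(a+b)}{ab(W-1)}-\frac{a+b-c}{ab}.$$
So $W$ can neither reach 1 nor blow up, and the solution is global. For large $p$ the right side is $p^{-1}\big((4+o(1))/(W-1)-2+o(1)\big)$. Thus $W\to3$.

Finally, by \eqref{GHODE}, $h=f/s$ satisfies
$$s\frac{\d h}{\d s}=\frac{h(3V_0-h^2)}{h^2-V_0},$$
up to an exponentially small error in case (AH). The function $\sqrt3+k_1/s+k_2/s^2$ solves this up to $O(s^{-3})$. Its difference $\delta$ from $h$ tends to zero and satisfies
$$s\,\d\delta/\d s=\big(-3+O(|\delta|+s^{-1})\big)\delta+O(s^{-3}).$$
This gives first $\delta=O(s^{-2})$ and then $\delta=O(s^{-3}\log s)$. Derivatives are estimated by differentiating the equation.
\end{proof}

The next form will let us cancel the mode $\zeta_0$.

\begin{lem}\label{zetalem}
On the models \emph{(LO)} and \emph{(S)}, let
$$g(s)=\exp\Big(-\int_s^\infty\frac{m}{D}\,\d s\Big)\quad\text{and}\quad\zeta=\d(g\theta_0).$$
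Then $\zeta$ is closed, self-dual and in $L^2$, and $g=1+O(s^{-1})$. On \emph{(S)} it is smooth. On \emph{(LO)} it is asymptotic at the nut to a non-zero multiple of $\zeta_0$.
\end{lem}

\begin{proof}
The restriction of $e_3\lrcorner\varphi$ is $D\sigma_1\w\sigma_2-\d s\w\theta_0$, and this is self-dual. Since $\d\theta_0=-m\sigma_1\w\sigma_2$, we have $\zeta=-(mg/D)\,e_3\lrcorner\varphi$. At infinity $D\sim2s^2$, so $g=1+O(s^{-1})$ and $|\zeta|=O(s^{-2})$, which is square-integrable. On (S) the function $D$ is smooth and positive, so $\zeta$ is smooth. On (LO), $D\sim2s$ as $s\to0$, so $g/D$ is asymptotic to a multiple of $s^{-3/4}$, that is, of $|q|^{-3/2}$.
\end{proof}

\section{Perturbation theory}\label{pertsec}

Our approximate solutions will have bounded local geometry and unbounded diameter. In this section we show that this is enough to correct them.

\subsection{Self-dual forms}

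The following standard piece of Hodge theory takes the place of an eigenvalue estimate.

\begin{lem}\label{L2lem}
On any oriented conformal 4-manifold there is a linear map which assigns to an anti-self-dual $L^2$ form $\beta$ a closed form $\Pi\beta$, such that
$$(\Pi\beta)^-=\beta\quad\text{and}\quad\|\Pi\beta\|_{L^2}\leq\sqrt2\,\|\beta\|_{L^2}.$$
In particular, $S\alpha=\alpha-\Pi(\alpha^-)$ is a self-dual form with $\d S\alpha=\d\alpha$, and $S$ is bounded on $L^2$ by a universal constant.
\end{lem}

\begin{proof}
Let $Z$ be the $L^2$ closure of the differentials of compactly supported 1-forms. By Stokes' theorem, $\|\xi^+\|=\|\xi^-\|$ for $\xi\in Z$. Hence $Z^-$ is a closed subspace, and the anti-self-dual forms orthogonal to it are weakly closed. Write $\beta=\xi^-+h$ with $\xi\in Z$ and $h\perp Z^-$, and set $\Pi\beta=\xi+h$.
\end{proof}

The symbol of $\d$ on $\Lambda^\pm$ is injective. Summing local estimates, we get
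\begin{equation}\label{elleq}
\|\eta\|_{W^{l,2}}\leq C\big(\|\d\eta\|_{W^{l-1,2}}+\|\eta\|_{L^2}\big)
\end{equation}
for sections of $\Lambda^\pm$, where $C$ depends only on $l$ and on bounds for the local geometry.

\begin{dfn}
Suppose that, near each of its singular points $z_1,\ldots,z_k$, a compact 4-fold $N$ is a graph over $q$ which is asymptotic to $C$. Projection to $q$ identifies the ends of $\Nhat=N\setminus\{z_1,\ldots,z_k\}$ with $(-\infty,0]\times L$. Let $r$ equal $e^t$ on the ends and be comparable to 1 elsewhere.

We measure forms using the metric $r^{-2}g_N$, which has cylindrical ends. We let $\|\eta\|_{W^l_\delta}$ be the $W^{l,2}$ norm of $r^{-\delta}\eta$. For 2-forms, $W^0_0$ is the usual $L^2$ space. A mode of order $\nu$ lies in $W^l_\delta$ exactly when $\nu>\delta$, and a normal vector of length $r^\mu$ corresponds to a 2-form of size $r^{\mu+2}$.
\end{dfn}

\begin{lem}\label{endlem}
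Consider a conformal structure on an end which is uniformly equivalent to that of $C$. Suppose its bundle $\Lambda^+$ is the graph of a map $E:\Lambda^+_C\to\Lambda^-_C$ with $|\nabla^jE|\leq Ke^{\kappa t}$ for $j\leq l$. Let $0\leq\delta_0<\delta_1\leq\delta_0+\kappa$, where $\delta_1$ is not an eigenvalue of $c_L$.

If $\eta\in W^0_{\delta_0}$ is self-dual and $\d\eta\in W^{l-1}_{\delta_1}$, then for $t\leq-1$ the form $\eta$ is a sum of modes with orders in $(\delta_0,\delta_1)$ and an element of $W^l_{\delta_1}$. All the terms are bounded by $C(\|\eta\|_{W^0_{\delta_0}}+\|\d\eta\|_{W^{l-1}_{\delta_1}})$.
\end{lem}

\begin{proof}
After multiplying by a cut-off function we may assume that $\eta$ vanishes near $t=0$. Local elliptic estimates give $\eta\in W^l_{\delta_0}$. Write $\eta=\eta_0+E\eta_0$ with $\eta_0=*\gamma+\gamma\w\d t$. Then $E\eta_0\in W^l_{\delta_1}$, so $\d\eta_0\in W^{l-1}_{\delta_1}$.

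By \eqref{cyleq}, $\d\eta_0$ controls $\d_L\!*\!\gamma$, and hence the exact part of $\gamma$. There is no harmonic part. The coexact part has eigencomponents satisfying $\gamma_\nu'-\nu\gamma_\nu=f_\nu$, where $\sum\|e^{-\delta_1t}f_\nu\|^2_{L^2}$ is controlled. We integrate from $0$ if $\nu>\delta_1$ and from $-\infty$ if $\nu<\delta_1$. By Young's inequality this gives solutions with weighted norm at most $|\nu-\delta_1|^{-1}\|e^{-\delta_1t}f_\nu\|_{L^2}$.

For $\nu<\delta_1$ a multiple of $e^{\nu t}$ remains, and it vanishes unless $\nu>\delta_0$. Local elliptic estimates bound the higher derivatives.
\end{proof}

Suppose $\kappa\geq\frac15$. We apply Lemma \ref{endlem} successively with the weights $0,\frac15,\frac25,\frac35$. If $\eta\in L^2$ is self-dual and $\d\eta\in W^{l-1}_{3/5}$, we find that
\begin{equation}\label{mueq}
\eta-\mu_j(\eta)\zeta_0\in W^l_{3/5}
\end{equation}
on the $j$th end, for a bounded linear functional $\mu_j$.

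\begin{dfn}
We call $N$ \emph{nondegenerate} if there are closed self-dual $L^2$ forms $h_1,\ldots,h_k$ on $\Nhat$ with $\mu_j(h_i)=\delta_{ij}$.
\end{dfn}

\begin{lem}\label{harmlem}
Suppose the ends satisfy the hypotheses of Lemma \ref{endlem} with $\kappa=\frac15$ and $l=1$. Let $\xi_1,\ldots,\xi_k$ be closed 2-forms with $\|\xi_i\|_{L^2}\leq K$, such that $\xi_i-\delta_{ij}\zeta_0\in W^1_{3/5}$ on the $j$th end. Suppose that $\xi_i^-$ is sufficiently small in $L^2(\Nhat)$, and in $W^1_{3/5}$ on the ends. Then $N$ is nondegenerate and $\|h_i\|_{L^2}\leq C$. The constants depend only on $k$, $K$ and the bounds on the ends.
\end{lem}

\begin{proof}
The form $S\xi_i=\xi_i^+-(\Pi\xi_i^-)^+$ is closed and self-dual. The second term is small in $L^2$, and its differential $-\d\xi_i^-$ is small in $W^0_{3/5}$ on the ends. So the matrix $\mu_j(S\xi_i)$ is close to the identity, and we take linear combinations.
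\end{proof}

\subsection{The perturbation theorem}

From now on $\delta=\frac{16}{5}$. We let $\mathcal{Y}$ be the Banach space of 2-forms on $\Nhat$ with norm $\|\alpha\|_{L^2}+\|\d\alpha\|_{W^{9}_\delta}$.

\begin{dfn}\label{admdfn}
Let $N$ be a compact connected 4-fold, embedded in a 7-manifold with closed $\GG_2$ structure $\varphi$, and smooth except at $z_1,\ldots,z_k$. We call $(\varphi,N)$ \emph{$(K,\eps)$-admissible} if the following hold.
\begin{itemize}
\item[(i)] A neighbourhood of each $z_i$ is identified, together with $\varphi$ and $N$, with the ball $|z|<4$ in the model (LO).
\item[(ii)] Every point of $N$ outside the balls $|z|<\frac12$ is the centre of a chart onto the unit ball, in which $N$ is a linear subspace and $\varphi$ and $g_\varphi^{-1}$ are bounded by $K$ in $C^{20}$.
\item[(iii)] $\varphi|_N=\d\alpha$ with $\|\alpha\|_{\mathcal{Y}}\leq\eps$.
\item[(iv)] There are closed 2-forms $\xi_i$ on $\Nhat$ with $\|\xi_i\|_{L^2}\leq K$ and $\|\xi_i^-\|_{L^2}\leq\eps$. The form $\xi_i$ equals $\zeta$ in the ball about $z_i$, and vanishes in the balls about the other $z_j$.
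\end{itemize}
Let $U$ be the union of these balls and a tube about $N$ whose width depends only on $K$, so that $U$ retracts onto $N$. Cover $U$ by balls $B_j$ of uniform size and bounded overlap. For a form $\beta$ on $U$, put $\|\beta\|^2=\sum_j\|\beta\|^2_{C^{20}(B_j)}$.
\end{dfn}

\begin{thm}\label{pertthm}
Given $k$ and $K$, there is $\eps>0$ with the following property. If $(\varphi,N)$ is $(K,\eps)$-admissible and $\varphi'=\varphi+\d\beta$ on $U$ with $\|\beta\|\leq\eps$, then $U$ contains an embedded $\varphi'$-coassociative 4-fold $N'$ homeomorphic to $N$. It has exactly $k$ singular points, all modelled on the Lawson--Osserman cone with $\kappa=\frac15$, and it is nondegenerate.
\end{thm}

\begin{proof}
All constants below depend only on $k$ and $K$. Choose a uniformly transverse complement $\mathcal{V}$ to $T\Nhat$ and a tubular neighbourhood map $\Exp$. Near the $z_i$ we take $\mathcal{V}$ to be the $x$ directions and $\Exp$ to be translation.

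Since $\varphi|_N=O(\eps)$, the image of $v\mapsto(v\lrcorner\varphi)|_N$ is a definite rank 3 subbundle. We use the conformal structure for which it is $\Lambda^+$. This is $O(\eps)$-close to the induced one, and equals it near the $z_i$. On the ends, Lemma \ref{endlem} applies with $\kappa=2$.

Fix a cut-off function $\chi$, equal to 1 on $|z|\leq2$ and supported in $|z|<3$. For $w=(w_0,w_1)\in\R^7\oplus\mathfrak{g}_2$ let $X_w=\chi\cdot(w_0+w_1z)$. We use one such parameter at each $z_i$. Let $\mathcal{X}$ be the space of pairs $(w,v)$, where $v$ is a section of $\mathcal{V}$, with norm $|w|+\|v\lrcorner\varphi\|_{W^{10}_\delta}$. Define
$$\mathcal{L}(w,v)=\big((X_w+v)\lrcorner\varphi\big)|_N.$$

\emph{The linear problem.} We claim that there is a bounded linear map $\mathcal{P}:\mathcal{Y}\to\mathcal{X}$ with $\d\mathcal{L}\mathcal{P}\alpha'=\d\alpha'$ for all $\alpha'\in\mathcal{Y}$.

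By (iv) and Lemmas \ref{zetalem} and \ref{harmlem}, there are forms $h_i$ with bounded $L^2$ norms. Set
$$\eta=S\alpha'-\sum_i\mu_i(S\alpha')h_i.$$
Then $\d\eta=\d\alpha'$ and $\mu_j(\eta)=0$ for all $j$. Apply Lemma \ref{endlem} with the weights $\frac35,\frac{19}{10},\delta$. On each end, $\eta$ is a sum of modes of order 2 and 3 and an element of $W^{10}_\delta$.

The model (LO) agrees with $(\varphi_0,C)$ up to relative error $O(r^2)$. So Proposition \ref{specprop} gives $w$, depending linearly on these modes, such that $\eta-(X_w\lrcorner\varphi)|_N\in W^{10}_\delta$ on the ends. This form is self-dual, so it equals $v\lrcorner\varphi$ for a unique $v$. Estimate \eqref{elleq} bounds it away from the ends, which proves the claim.

\emph{The nonlinear problem.} For 3-forms $\psi$ near $\varphi_0$, choose $T(\psi)\in\GL(7,\R)$ smoothly so that $T(\psi)^*\psi=\varphi_0$ and $T(\varphi_0)=I$. Let $\Psi_w$ be the diffeomorphism obtained by using $\chi$ to interpolate between the identity and
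$$z\mapsto w_0+T(\varphi'|_{w_0})e^{w_1}z.$$
Then $\Psi_w^*\varphi'$ equals $\varphi_0$ at each $z_i$.

Put $\Phi=\Psi_w\circ\Exp_v$. Join the inclusion of $\Nhat$ to $\Phi$ by scaling $v$ and interpolating linearly to $\Psi_w$. The homotopy formula gives $\Phi^*\varphi=\varphi|_N+\d\mathcal{I}(w,v)$, so
$$\Phi^*\varphi'=\d\mathcal{A}(w,v),\qquad\text{where }\mathcal{A}=\alpha+\Phi^*\beta+\mathcal{I}.$$
When $\beta=0$, the derivative of $\mathcal{I}$ at the origin is $\mathcal{L}$, because $\varphi=\varphi_0+O(|z|^2)$. Let $\mathcal{G}=\mathcal{A}-\mathcal{L}$. For small ${\bf u},{\bf u}'\in\mathcal{X}$ we have
\begin{equation}\label{quadeq}
\begin{gathered}
\|\mathcal{G}(0)\|_{\mathcal{Y}}\leq C\eps,\\
\|\mathcal{G}({\bf u})-\mathcal{G}({\bf u}')\|_{\mathcal{Y}}\leq C(\eps+\|{\bf u}\|+\|{\bf u}'\|)\|{\bf u}-{\bf u}'\|.
\end{gathered}
\end{equation}

To see this, note that both $\mathcal{A}-\alpha$ and $\d\mathcal{A}=\Phi^*\varphi'$ depend pointwise on $w$, $v$ and $\nabla v$ only. On each $B_j$ away from the ends, \eqref{quadeq} follows from Taylor's theorem and the fact that $W^{9,2}$ is an algebra. We then sum the squares of these estimates, bounding one factor in each product by its supremum over $j$.

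On the ends we argue in the same way on unit pieces of the cylinder. The $L^2$ estimate is immediate there, since the forms involved are bounded in the metric $g_N$. For the weighted estimate write
$$\Phi^*\varphi'=\Exp_v^*(\Psi_w^*\varphi'-\varphi)+\Exp_v^*\varphi.$$
The form $\Psi_w^*\varphi'-\varphi$ is smooth, has size $O(|w|+\eps)$ and vanishes at $z_i$. So the first term is $O(r^4)$, and $4>\delta$. The nonlinear part of the second term is $r^3$ times an expression at least quadratic in $r^{-3}v\lrcorner\varphi$ and its first derivative. It lies in $W^9_{2\delta-3}\subseteq W^9_\delta$, since $\delta>3$. This proves \eqref{quadeq}.

For small $\eps$, the map $\alpha'\mapsto-\mathcal{G}(\mathcal{P}\alpha')$ therefore has a fixed point in $\mathcal{Y}$ of norm $O(\eps)$. For $(w,v)=\mathcal{P}\alpha'$ we get $\Phi^*\varphi'=0$. So $N'=\Phi(N)$ is embedded and coassociative. Elliptic regularity shows that it is smooth away from the singular points. Applied on rescaled annuli, it also gives $|\nabla^jv|=O(r^{6/5-j})$ for all $j$, in the metric $g_N$. Thus the singularities have the required form in the coordinates given by $\Psi_w$.

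Finally, the conformal structure of $N'$, pulled back by $\Phi$, differs from the one used above by $O(\eps)$. On the ends the difference is $O(\eps r^{1/5})$ in $C^1$. So the same forms $\xi_i$, suitably normalized, satisfy the hypotheses of Lemma \ref{harmlem} on $N'$. Hence $N'$ is nondegenerate.
\end{proof}

\section{Compact $\GG_2$ manifolds}\label{G2sec}

In this section we construct the ambient manifold. The $K3$ surfaces are a special case of those in \cite{Foscolo}. We give a short proof of their existence, because we need a symmetry group and a particular estimate.

Let $R$ be large and put $\rho=\log^2R$. From now on, $\chi$ is a function of $s/\rho$ which equals 1 for $s\leq\rho/2$ and 0 for $s\geq\rho$. Constants are independent of $R$.

\subsection{A collapsing $K3$ surface}

Let $H(Y)$ be a $\Z^3$-periodic harmonic function with poles $m/|Y-Y_0|$, where
$$m=-2\ \text{ for }Y_0\in\Z^3,\qquad m=\tfrac12\ \text{ for }Y_0\in\Z^3+(\pm\tfrac14,\pm\tfrac14,0).$$
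It exists because the charges sum to zero, and it is even in each variable. We add a constant so that $H=-2/|Y|+O(|Y|^2)$ at 0. Put $y=RY$ and
$$V=1+R^{-1}H(y/R).$$
There is a circle bundle with $\d\theta=*\d V$ over the complement of the poles in $\R^3$, and it is unique because this complement is simply connected. Define
$$\iota_0(Y)=-Y,\quad\iota_1(Y)=(Y_1,1-Y_2,-Y_3),\quad\iota_2(Y)=(-Y_1,Y_2,1-Y_3).$$

These maps and the translations in $2\Z^3$ preserve $V$. They also preserve the union $\mathcal{K}$ of the planes $Y_i\in\frac12+\Z$. These planes contain no poles, and the normal derivative of $V$ vanishes on them. So $\theta$ is flat on the simply connected complex $\mathcal{K}$, and it has a parallel section there.

Each of our maps $g$ has a unique lift which preserves this section and satisfies $g^*\theta=(\det g)\theta$. By uniqueness the lifts form a group action. We obtain a circle bundle $P$ over the punctured torus $\{Y\in\R^3/2\Z^3\}$, with an action of $\langle\iota_0,\iota_1,\iota_2\rangle\cong\Z_2^3$.

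Near a pole, $V-V_0$ is smooth and harmonic. So we may identify $P$ with the model bundle in such a way that $\theta-\theta_0$ is a smooth form in $y$. By the radial Poincar\'e lemma, the Gibbons--Hawking triple of $V$ is then
\begin{equation}\label{gammaeq}
\omega^{\rm GH}=\omega^0+\d\gamma,\qquad\gamma=O(R^{-1}\rho^C)\ \text{ for }s\leq3\rho,
\end{equation}
where $\gamma$ is a triple of smooth 1-forms in $y$. The same holds with $m=0$ about a point whose distance from the poles is comparable to $R$.

At the points of $\Z^3$ we have the better bound $\gamma=O(R^{-3}\rho^C)$. There we can also match $\iota_0$ with the deck transformation of the model, since any two such lifts of $-1$ are conjugate under the circle action.

The Atiyah--Hitchin triple is $\omega^0+\d\gamma'$, where $\gamma'$ is $\SO(3)$-equivariant and decays exponentially. Indeed, the components of a closed equivariant triple are Lie derivatives of one another, so Cartan's formula provides such a primitive.

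\begin{dfn}
Add the 32 nuts to $P$, remove neighbourhoods of the 8 poles of charge $-2$, and divide by $\iota_0$. Let $X$ be the closed 4-manifold obtained by gluing in 8 copies of the Atiyah--Hitchin manifold. Let $\hat\omega$ be the closed triple which equals
$$\omega^0+\d\big(\chi\gamma'+(1-\chi)\gamma\big)$$
in the gluing regions, the Atiyah--Hitchin triple inside them, and $\omega^{\rm GH}$ elsewhere.
\end{dfn}

The group $\Gamma=\langle\iota_1,\iota_2\rangle$ permutes the 8 poles freely, so we can glue equivariantly. Then $\iota_1$ and $\iota_2$ act on $\hat\omega$ by $\diag(1,-1,-1)$ and $\diag(-1,1,-1)$.

The elements $\iota_1\iota_2$, $\iota_0\iota_1$, $\iota_0\iota_2$ and $\iota_0\iota_1\iota_2$ act freely on $\R^3/2\Z^3$. Each of $\iota_1,\iota_2$ fixes four circles in $\mathcal{K}$, and it fixes the fibres over them pointwise because it preserves the parallel section. Hence $\iota_1\iota_2$ acts freely on $X$, while $\iota_1$ and $\iota_2$ each fix two 2-tori.

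\begin{prop}\label{K3prop}
For large $R$, $X$ is a $K3$ surface. There is a $\Gamma$-equivariant triple of 1-forms $\gamma^X$, of size $O(R^{-1})$ in any fixed Sobolev norm, such that $\omega=\hat\omega+\d\gamma^X$ is hyperk\"ahler after its components are multiplied by constants close to 1.
\end{prop}

\begin{proof}
We use Donaldson's definite triples \cite{Donaldson}. Give $X$ the metric for which $\hat\omega$ spans $\Lambda^+$ and the volume form is ${\rm vol}=\frac16\sum\hat\omega_i^2$. It has uniformly bounded geometry and diameter $O(R)$. Write $\hat\omega_i\w\hat\omega_j=2Q_{ij}{\rm vol}$. Then $Q-I$ is supported in the gluing regions, and it is $O(R^{-3}\rho^C)$ in every $W^{l,2}$.

The 16 nuts and 8 copies of $\R{\mathbb P}^2$ give $\chi(X)=24$. Since $\Lambda^+$ is trivial, the signature is $-16$. Since $P$ has non-zero Euler class, $H^1(P)$ is spanned by the $\d y_i$, and $\iota_0$ reverses them. So $b^1(X)=0$ by Mayer--Vietoris. Hence $b^2_+(X)=3$, and the $\hat\omega_i$ span the harmonic self-dual forms.

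Let $\Sigma$ be a function with values in symmetric matrices. Apply Lemma \ref{L2lem} with the opposite orientation to get a closed triple $\Sigma\hat\omega+B(\Sigma)$, with $B(\Sigma)$ anti-self-dual. By \eqref{elleq}, $B$ is uniformly bounded on $W^{l,2}$. The triple $\tilde\omega=\hat\omega+\Sigma\hat\omega+B(\Sigma)$ is hyperk\"ahler if
$$\Sigma Q+Q\Sigma=I-Q-\Sigma Q\Sigma-\frac{B(\Sigma)\w B(\Sigma)}{2\,{\rm vol}}.$$
For $l\geq3$, the contraction mapping theorem gives a unique small solution, of norm $O(R^{-3}\rho^C)$. It is equivariant by uniqueness and smooth by ellipticity. As $\chi(X)=24$, $X$ is a $K3$ surface.

By the proof of Lemma \ref{L2lem}, $\tilde\omega-\hat\omega$ is the sum of an exact triple and a harmonic triple ${\bf c}\,\hat\omega$. The constant matrix ${\bf c}$ is diagonal by equivariance. So $\omega=(I+{\bf c})^{-1}\tilde\omega$ has the form $\hat\omega+\d\gamma^X$, where $\gamma^X$ is coexact and $\d\gamma^X=O(R^{-3}\rho^C)$ in $W^{l,2}$.

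For the hyperk\"ahler metric, $\d^+$ is injective on coexact 1-forms and $\Lambda^+$ is trivialized by parallel forms. So every eigenvalue of the Laplacian on coexact 1-forms is a positive eigenvalue on functions. It is therefore at least $C^{-1}R^{-2}$, by \cite{LiYau}. The two metrics are uniformly equivalent, and $\gamma^X$ is the primitive of least $L^2$ norm. Hence $\|\gamma^X\|_{L^2}\leq CR\|\d\gamma^X\|_{L^2}$. Elliptic estimates complete the proof.
\end{proof}

\subsection{Resolution of the orbifold}

Fix $n\geq1$, and let $\lambda$ be close to $\sqrt3$. Let $T_x=\R^3/(2n\lambda R\,\Z^3)$, with $\Gamma$ acting by
$$\iota_1(x)=(x_1,-x_2,-x_3),\qquad\iota_2(x)=(-x_1,x_2,n\lambda R-x_3).$$
Substituting $\omega$ in \eqref{phieq} gives a $\Gamma$-invariant $\GG_2$ structure $\varphi_R$ on $T_x\times X$. After constant rescalings of the $x_i$ and $\omega_i$ it is the product structure of a hyperk\"ahler triple, so it is torsion-free. Let
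$$\mathcal{O}=(T_x\times X)/\Gamma.$$

We use the following result.

\begin{thm}[{Joyce--Karigiannis \cite[Theorem 1.1]{JoyKar}}]\label{JKthm}
Let $\iota$ be an involution of a compact torsion-free $\GG_2$ manifold $(M_0,\varphi)$ which preserves $\varphi$. Suppose its fixed locus $F$ is a non-empty 3-fold with a nowhere vanishing closed and coclosed 1-form. Then there is a resolution $\pi:M\to M_0/\langle\iota\rangle$, whose exceptional set is an $\mathcal{S}^2$-bundle over $F$, with
$$\pi_1(M)\cong\pi_1(M_0/\langle\iota\rangle),\qquad b^j(M)=b^j(M_0/\langle\iota\rangle)+b^{j-2}(F).$$
It has torsion-free $\GG_2$ structures $\tilde\varphi_t$ converging to $\pi^*\varphi$ in $C^0$ away from the exceptional set as $t\to0$. They have holonomy $\GG_2$ if $\pi_1(M)$ is finite.
\end{thm}

\begin{prop}\label{Mprop}
The orbifold $\mathcal{O}$ has such a resolution $M$. It is simply connected, it has $b^2=12$ and $b^3=43$, and its diffeomorphism type does not depend on $n$, $\lambda$ or large $R$.

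If $U'$ is a relatively compact domain in the smooth part of $\mathcal{O}$, there are embeddings $F_t:U'\to M$, converging uniformly to the inclusion, such that $F_t^*\tilde\varphi_t\to\varphi_R$ smoothly.
\end{prop}

\begin{proof}
Take $M_0=(T_x\times X)/\langle\iota_1\iota_2\rangle$ and $\iota=\iota_1$. Each of $\iota_1,\iota_2$ fixes 8 products of a circle and a 2-torus, and $\iota_1\iota_2$ permutes these freely. So $F$ consists of 8 three-tori, each with a parallel 1-form $\d x_1$ or $\d x_2$. Theorem \ref{JKthm} applies, and the resolution data vary continuously with the parameters.

The orbifold fundamental group acts on $\R^3\times X$. Its elements with fixed points include $\iota_1$ composed with lattice translations in $x_2,x_3$, and $\iota_2$ composed with lattice translations in $x_1,x_3$. These generate the whole group, so $\mathcal{O}$ is simply connected by \cite{Armstrong}.

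By the Lefschetz formula, each non-trivial element of $\Gamma$ has trace $-2$ on $H^2(X)$. So the trivial character occurs 4 times and each other character 6 times. Thus $b^2(\mathcal{O})=4$ and $b^3(\mathcal{O})=19$, which gives the Betti numbers of $M$.

The metrics of $\tilde\varphi_t$ are Ricci-flat and converge in $C^0$ near $\overline{U'}$. By Anderson's regularity and compactness theorems \cite{Anderson}, they converge smoothly after pulling back by embeddings $F_t$ which tend uniformly to the inclusion. The parallel forms $F_t^*\tilde\varphi_t$ are then smoothly precompact. They converge weakly to $\varphi_R$, because the $F_t$ are uniformly Lipschitz. So they converge smoothly.
\end{proof}

\section{Examples of coassociative 4-folds with Lawson--Osserman singularities}\label{exsec}

We now construct an admissible pair in $\mathcal{O}$ and prove Theorem \ref{mainthm}. Given $k$, fix $n$ with $32n^3>k$.

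\subsection{The approximate solution}

Fix $\bfd\in\R^3$ with irrational coordinates, and let $\hat T=\R^3/(2nR\,\Z^3)$. We start from the flat sheet
$$\{x=\lambda R\bfd+\lambda y\,:\,y\in\hat T\}.$$
In the coordinates $\bar X=x/(\lambda R)$ and $Y$, it is the 3-torus $\Lambda=\{\bar X-Y\equiv\bfd\bmod2\Z^3\}$. We let $\iota_0$ act trivially on $x$. The images of $\Lambda$ under $\langle\iota_0,\iota_1,\iota_2\rangle$ meet it as follows.
\begin{itemize}
\item If $g\in\Gamma\setminus\{1\}$, then $g\Lambda$ is parallel to $\Lambda$ and disjoint from it, by the choice of $\bfd$. In particular $\Lambda$ avoids the fixed loci of $\Gamma$.
\item The torus $\iota_0\Lambda$ meets $\Lambda$ exactly where $Y\in\Z^3$, and $\iota_0$ fixes these points.
\item If $g\in\Gamma\setminus\{1\}$ has linear part $g_0$, then $\iota_0g\Lambda$ meets $\Lambda$ transversely at finitely many points, which have $Y\in\frac12(g_0\bfd-\bfd)+\frac12\Z^3$. We call these \emph{crossings}.
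\end{itemize}
A crossing has exactly two irrational coordinates, and which two they are determines $g$. So the crossings are distinct from the poles and no three sheets meet. Since $\iota_0g$ acts freely, it pairs the crossings associated with $g$.

We next correct the flat sheet to second order in $R^{-1}$. Write $F(B,V)=\det B-V\tr B$, and let $\sigma_2(B)$ be the second elementary symmetric function of the eigenvalues. Then
\begin{equation}\label{Feq}
F(\sqrt3I+B,1+h)=2\tr B-3\sqrt3\,h-h\tr B+\sqrt3\,\sigma_2(B)+\det B.
\end{equation}
Define periodic functions $U_j(Y)$ and constants $\lambda_j$ by requiring that the matrices $B_j=\nabla^2U_j+\lambda_jI$ satisfy
$$2\tr B_1=3\sqrt3\,H,\qquad2\tr B_2=H\tr B_1-\sqrt3\,\sigma_2(B_1).$$
The right sides are integrable, and the $\lambda_j$ are fixed by their mean values.

At a pole, which we place at $Y=0$, the function $U_1-k_1|Y|$ is smooth, with $k_1$ as in \eqref{asymeq}. It follows that $\Delta(U_2-k_2\log|Y|)=O(|Y|^{-1})$. By the embedding $W^{2,2}\subseteq C^{0,1/2}$ and rescaled Schauder estimates,
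$$U_2=k_2\log|Y|+\text{constant}+O(|Y|^{1/2}).$$
For a parameter $\epsilon$ with $|\epsilon|\leq\log^2R$, set
\begin{gather*}
\lambda=\sqrt3+\lambda_1R^{-1}+\lambda_2R^{-2}+\epsilon R^{-3},\\
u_{\rm out}=\tfrac12\lambda|y|^2+RU_1(y/R)+U_2(y/R).
\end{gather*}

Consider the sheet $\{x=\lambda R\bfd+\nabla u_{\rm out}\}$ in $T_x\times P$. Away from the poles it stays within a bounded distance of the flat one. Near the crossings its slope differs from the flat slope by $O(R^{-1})$. So each crossing persists, moves a bounded distance, and depends continuously on $\epsilon$.

We call the poles and these perturbed crossings in $\hat T$ the \emph{centres}. Their mutual distances are comparable to $R$. Let $s$ be the distance to the nearest centre. By \eqref{Feq},
\begin{equation}\label{outeq}
F(\nabla^2u_{\rm out},V)=6\epsilon R^{-3}+O(s^{-3})\qquad\text{for }s\geq\rho.
\end{equation}

Assign a model from Proposition \ref{modelprop} to each centre:
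\begin{itemize}
\item (LO) to $k$ of the $32n^3$ poles of charge $\frac12$, and (S) to the others;
\item (AH) to each pole of charge $-2$;
\item (L) to each pair of crossings.
\end{itemize}
Let $u_0=\int f\,\d s$ be the potential of the model. Compare \eqref{asymeq} with the expansions of $U_1$ and $U_2$, and note that $R^{-1/2}\rho^C$ is smaller than every power of $\rho^{-1}$. We find an affine function $\ell$ with
\begin{equation}\label{matcheq}
\nabla^j(u_{\rm out}-u_0-\ell)=O(\rho^{-1-j}\log\rho)\qquad\text{for }\rho\leq s\leq2\rho.
\end{equation}
At a crossing we take $\ell$ tangent to $u_{\rm out}$. Let $u$ interpolate, by a cut-off function of $s/\rho$, between $u_0+\ell$ at $s=\rho$ and $u_{\rm out}$ at $s=2\rho$.

\begin{dfn}
Let $N\subseteq\mathcal{O}$ be the image of $\{x=\lambda R\bfd+\nabla u\}$ over the region $s\geq\rho$ of $\hat T$, completed in each region $s\leq\rho$ by the assigned model, translated in $x$ by $\lambda R\bfd+\nabla\ell$.
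\end{dfn}

At a pair of crossings the two sheets pass through the same circle, by our choice of $\ell$. They have slopes close to $\pm\sqrt3$, so they match the two ends of (L). At a pole of charge $-2$ the sheet is identified with its image under $\iota_0$, and it matches the single end of (AH).

The compact connected 4-fold $N$ stays within a bounded distance of the flat sheet. The flat sheets approach one another only at the points listed above, where $N$ is given by embedded models on regions of radius $\rho\to\infty$. So $N$ is embedded, and its distance from the singular set of $\mathcal{O}$ is comparable to $R$. The models have bounded geometry by \eqref{asymeq}. Hence the charts required in Definition \ref{admdfn}(ii) exist uniformly in $R$.

We now define a reference $\GG_2$ structure $\varphi$ near $N$. We start from the form $\hat\varphi$ given by $\hat\omega$, and leave it unchanged at the centres of type (AH). At each other centre, \eqref{gammaeq} gives $\hat\varphi=\varphi^{\rm model}+\d\beta_c$ with $\beta_c=\sum\d x_i\w\gamma_i$, and we replace $\hat\varphi$ by $\hat\varphi-\d(\chi\beta_c)$.

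Then $\varphi$ is the model structure for $s\leq\rho/2$ and the Gibbons--Hawking structure for $s\geq\rho$. Moreover,
\begin{equation}\label{betaeq}
\varphi_R=\varphi+\d\beta_R,\qquad\|\beta_R\|=O(R^{-1}\rho^C),
\end{equation}
where $\beta_R=\sum_i\d x_i\w\gamma^X_i+\sum_c\chi\beta_c$. Here we use Proposition \ref{K3prop}, the Sobolev embedding theorem, and the fact that each unit ball in $X$ lies under boundedly many of the balls $B_j$.

\subsection{Error estimates}

\begin{lem}\label{primlem}
Let $e$ be a function on $\hat T$ with integral zero which vanishes for $s\leq\rho/2$. Then $e\,\d y_{123}=\d\sigma$ for a 2-form $\sigma$ which vanishes for $s\leq\rho/4$ and satisfies $\|\sigma\|_{L^2}\leq C\|e\|_{L^{6/5}}$.
\end{lem}

\begin{proof}
The form $\sigma_0=*\d\Delta^{-1}e$ satisfies the estimate, by the scale-invariant Sobolev inequality on $\hat T$. On each ball $s\leq\rho/2$ it is closed, so it has a primitive with $L^2$ norm at most $C\rho\|\sigma_0\|_{L^2}$. Cut off this primitive between $\rho/4$ and $\rho/2$, and subtract its differential from $\sigma_0$.
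\end{proof}

Such a form $\sigma$ pulls back to $N$ with comparable $L^2$ norm.

\begin{prop}\label{admprop}
There is $K$ such that, for every $\eps>0$ and all sufficiently large $R$, the parameter $\epsilon$ can be chosen to make $(\varphi,N)$ $(K,\eps)$-admissible.
\end{prop}

\begin{proof}
We have already checked (i) and (ii). We claim that $\varphi|_N=e\,\d y_{123}$ for a function $e$ on $\hat T$ which vanishes for $s\leq\rho/2$. For $s\geq\rho$ this is Lemma \ref{graphlem}.

For $\rho/2\leq s\leq\rho$, $N$ is the model, so $\varphi|_N$ comes from the terms involving $\gamma$ and $\gamma'$. The former are pulled back from $\hat T$. The latter give an exact $\SO(3)$-invariant 3-form on the product of an interval with $\SO(3)/\Z_2$. Invariance under $\Z_2$ leaves only the components $\d s\w\sigma_1\w\sigma_2$ and $\sigma_1\w\sigma_2\w\sigma_3$, and exactness excludes the second. This proves the claim.

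By \eqref{gammaeq}, \eqref{outeq} and \eqref{matcheq},
$$e=O(\rho^{-3}\log\rho)\ \text{ for }s\leq2\rho,\qquad e=6\epsilon R^{-3}+O(s^{-3})\ \text{ for }s\geq2\rho.$$
Therefore
$$\int_{\hat T}e=6(2n)^3(1+o(1))\,\epsilon+O(\log R).$$
This is continuous in $\epsilon$ and has opposite signs at $\epsilon=\pm\log^2R$. We choose $\epsilon$ so that it vanishes. We also have
$$\|e\|_{L^{6/5}}+\|e\|_{W^{9,2}}=O(\rho^{-1/2}\log\rho+R^{-1/2}\log^2R)\to0.$$
Lemma \ref{primlem} now gives (iii).

For (iv), use Lemma \ref{zetalem} to define, at each centre of type (LO) or (S),
$$\tilde\zeta=\d\big(\chi(g-1)\theta_0\big)+\chi\,\d\theta_0.$$
This equals $\zeta$ for $s\leq\rho/2$ and vanishes for $s\geq\rho$. Its $L^2$ norm over $s\geq\rho/4$ is $O(\rho^{-1/2})$. Its differential $\d\chi\w\d\theta_0$ is pulled back from $\hat T$, has $L^{6/5}$ norm $O(\rho^{-1/2})$, and has integral $2\pi$ for both models.

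There is at least one centre of type (S). Let $\tilde\zeta_*$ be the form there, and let $\tilde\zeta_i$ be the form at $z_i$. Lemma \ref{primlem} gives $\sigma$ with $\d\sigma=\d(\tilde\zeta_i-\tilde\zeta_*)$. Then
$$\xi_i=\tilde\zeta_i-\tilde\zeta_*-\sigma$$
is closed and has bounded $L^2$ norm. For $s\leq\rho/4$ it equals $\pm\zeta$ or $0$, and so is self-dual. Elsewhere its $L^2$ norm is $O(\rho^{-1/2})$. This proves (iv).
\end{proof}

\subsection{Persistence of the singularities}

It remains to rule out a cohomological obstruction. We regard $N$ as a subset of $M$.

\begin{lem}\label{cohlem}
The restriction map $H^3(M)\to H^3(N)$ is zero.
\end{lem}

\begin{proof}
As for any resolution by a bundle of Eguchi--Hanson spaces, $H^3(M)$ is spanned by $\pi^*H^3(\mathcal{O})$ and by classes supported near the exceptional set; see \cite[$\S$6]{JoyKar}. So it suffices to show that $H_3(N)\to H_3(\mathcal{O})$ is zero.

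Cut the oriented topological manifold $N$ along the cross-sections $\mathcal{S}^2\times\mathcal{S}^1$ of the necks (L). What remains is a circle bundle with non-zero Euler class over the punctured $\hat T$, capped off by pieces with $b^1=0$ and connected boundary. Its first cohomology is spanned by the $\d y_j$. By Poincar\'e duality, $H_3(N)$ is spanned by the cross-sections and by the parts $Z_j$ of $N$ lying over 2-tori $\{y_j=\text{constant}\}$ which avoid the regions $s\leq2\rho$. The cross-sections bound in $\mathcal{O}$.

In $T_x\times X$, the cycle $Z_j$ is homologous to the corresponding cycle in the flat sheet. The class of this cycle does not depend on $\bfd$. Nor does it depend on the constant value of $y_j$: passing a pole changes it by a cycle in the product of a ball with Taub--NUT space or the Atiyah--Hitchin manifold, and these products have $H_3=0$.

Some element of $\Gamma$ reverses $y_j$. It reverses the orientation of the 2-torus and preserves $\theta$, so it sends $[Z_j]$ to $-[Z_j]$. Hence $[Z_j]$ vanishes in $H_3(\mathcal{O})$.
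\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $K$ be given by Proposition \ref{admprop} and $\eps$ by Theorem \ref{pertthm}. Fix $R$ so large that $(\varphi,N)$ is $(K,\eps)$-admissible and $\|\beta_R\|\leq\eps/2$ in \eqref{betaeq}. Let $U'$ be a slightly larger neighbourhood of $N$ than $U$, which also retracts onto $N$. Let $M$, $\tilde\varphi_t$ and $F_t$ be given by Proposition \ref{Mprop}.

Let $\varphi'$ be any closed 3-form on $M$. By Lemma \ref{cohlem}, $F_t^*\varphi'$ is exact on $U'$ for small $t$. So is $\varphi_R$, by \eqref{betaeq} and Definition \ref{admdfn}(iii).

Take $t$ small, and then $\varphi'$ sufficiently close to $\tilde\varphi_t$. Then $F_t^*\varphi'-\varphi_R$ is exact and as small as we like in $C^\infty$. So it equals $\d\beta'$ on $U$ with $\|\beta'\|\leq\eps/2$. Theorem \ref{pertthm}, with $\beta=\beta_R+\beta'$, gives a 4-fold whose image under $F_t$ is the one required. The structure $\tilde\varphi_t$ has holonomy $\GG_2$ because $M$ is simply connected.
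\end{proof}

\section{Desingularization}\label{desingsec}

The 4-folds we have constructed are nondegenerate, so Theorem \ref{smooththm} follows from our last result. Gluing with a matching condition of this kind is due to Lotay \cite{Lotayobs}. We give a direct proof in our case, based on Lemma \ref{L2lem}.

\begin{thm}
Let $N$ be a compact nondegenerate coassociative 4-fold for a closed $\GG_2$ structure $\varphi$, whose singularities are modelled on the Lawson--Osserman cone with $\kappa=\frac15$. For small $\tau>0$ there are smooth compact coassociative 4-folds $N_\tau$ which converge to $N$ as $\tau\to0$, smoothly away from the singular points. At each singular point, $\tau^{-1}N_\tau$ converges smoothly on compact sets to $A$.
\end{thm}

\begin{proof}
Choose $\mathcal{V}$ and $\Exp$ as in the proof of Theorem \ref{pertthm}. Let $v$ be the section of $\mathcal{V}$ with $(v\lrcorner\varphi)|_N=c_A\sum h_i$. By \eqref{mueq}, near each singular point
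$$v=c_A|q|^{-3/2}y/s+O(|q|^{-7/5})$$
in the Euclidean norm.

Put $r_\tau=\tau^{31/32}$. Let $N^0_\tau$ be $\Exp_{\tau^{5/2}v}(N)$ for $r\geq2r_\tau$ and $\tau A$ for $r\leq r_\tau$. In between, both are graphs over $q$, and we interpolate using a cut-off function. Extend $r$ over $\tau A$ as a smooth function comparable to $|z|$, so that $r\geq C^{-1}\tau$. The metrics $r^{-2}g$ on $N_\tau^0$ have uniformly bounded geometry, and we measure forms with them.

By \eqref{Aeq}, the terms of order $\tau^{5/2}$ in the two graphs match to leading order. In the transition region, the 2-form corresponding to their difference therefore has size
$$O\big(r_\tau^{16/5}+\tau^{5/2}r_\tau^{3/5}+\tau^5r_\tau^{-2}\big)=O(\tau^{49/16}).$$
The form $\varphi|_{N^0_\tau}$ satisfies the same bound there.

On the inner piece, $\varphi|_{N^0_\tau}$ has a primitive of size $O(r^4)$, since $\varphi-\varphi_0=O(|z|)$. On the outer piece it has a primitive of size $O(\tau^5r^{-2})$, by the homotopy formula and the fact that $v\lrcorner\varphi$ is closed. Cut off these primitives and subtract their differentials. This leaves a closed 3-form of size $O(\tau^{49/16})$, supported in copies of $I\times\mathcal{S}^3$, where $I$ is an interval of fixed length. Since $H^3_c(I\times\mathcal{S}^3)=0$, we conclude that
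$$\varphi|_{N^0_\tau}=\d\alpha,\qquad\|\alpha\|_{L^2}+\|\d\alpha\|_{W^{9,2}}=O(\tau^{49/16}).$$

Define $\Lambda^+$ on $N^0_\tau$ as in the proof of Theorem \ref{pertthm}. The deformation corresponding to $\eta\in\Lambda^+$ is coassociative if
$$\d(\alpha+\eta+\mathcal{Q}(\eta))=0,$$
where $\mathcal{Q}$ is the nonlinear part of the homotopy formula. Both $\mathcal{Q}(\eta)$ and $\d\mathcal{Q}(\eta)$ are $r^3$ times expressions at least quadratic in $r^{-3}\eta$ and its first derivative.

By Lemma \ref{L2lem} and \eqref{elleq}, the map $\eta\mapsto-S(\alpha+\mathcal{Q}(\eta))$ therefore has Lipschitz constant $O(\tau^{-3}\tau^{49/16})=O(\tau^{1/16})$ on a ball of radius $C\tau^{49/16}$ in $W^{10,2}$. It preserves this ball for suitable $C$, so it has a fixed point. The resulting 4-fold $N_\tau$ is coassociative, and smooth by elliptic regularity. Its displacement from $N_\tau^0$ is $O(\tau^{1/16})$ relative to the local scale $r$. Hence it is embedded and has the stated limits.
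\end{proof}

\end{document}
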